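\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\mathrm d}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\tg}{\tilde\gamma}
\newcommand{\G}{\mathcal G}
\newcommand{\Q}{\mathcal Q}
\newcommand{\W}{\mathcal W}
\newcommand{\J}{\mathcal J}
\newcommand{\A}{\mathfrak A}
\newcommand{\sh}{\mathsf h}
\newcommand{\sE}{\mathsf E}

\begin{document}

\title[Superdiffusion from a Hamiltonian dynamics]{Fractional superdiffusion of energy and its thermal boundary conditions from a Hamiltonian dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an unpinned chain of $n+1$ atoms with Langevin heat baths at its ends. The bulk follows an autonomous anharmonic Hamiltonian dynamics, with no noise. Each spring carries one internal degree of freedom: a light ray in a frozen, randomly layered medium whose refractive index depends on the stretch. No parameter of the Hamiltonian depends on $n$. We prove that, on the time scale $n^{3/2}(\log\log n)^{1/2}$, the equilibrium correlations of the energy converge to those of a fractional heat equation of order $3/2$. We also identify the boundary conditions. A jump of the limiting L\'evy process that reaches a bath with coupling $\tg$ is reflected with probability $(1-\tg)^2/(1+\tg)^2$ and is absorbed otherwise. Limits of this kind were previously obtained for chains with a stochastic perturbation in the bulk.
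\end{abstract}

\maketitle

\section{Introduction}

In a one-dimensional solid that is free to translate, long sound waves are weakly damped and carry heat over large distances. For anharmonic chains, simulations and fluctuating hydrodynamics predict that Fourier's law is then replaced by a fractional heat equation \cite{LLP,Sp}; see \cite{LLP26} for a recent survey. The mathematical theory concerns harmonic chains in which a conservative noise takes the place of the nonlinearity. The divergence of their conductivity was proved in \cite{BBO}, and the fractional equation was derived in \cite{JKO,BGJ}. It survives an anharmonicity that vanishes in the scaling limit \cite{BGJS}.

Komorowski and Olla \cite{KO} (see also \cite{KO26}) attached heat baths to the harmonic chain with momentum exchange and derived non-local boundary conditions. They note the lack of rigorous results for anharmonic Hamiltonian dynamics, and they expect such dynamics to produce superdiffusion with boundary conditions of the same type. We prove this for one such dynamics.

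\subsection*{Model.}
The atoms $x=0,\dots,n$ have momenta $p_x$, and the bonds $x=1,\dots,n$ have stretches $r_x=q_x-q_{x-1}$. Each bond also has a pair of conjugate variables $s_x\in\bbR$, $I_x>0$. The Hamiltonian is
\begin{equation}\label{H}
\mathcal H_n=\sum_{x=0}^n\frac{p_x^2}2+\sum_{x=1}^n\Big(\frac{r_x^2}2+\frac{I_x}{m_x(r_x,s_x)}\Big).
\end{equation}
The last term is the Hamiltonian of geometrical optics, for a ray with position $s_x$ in a fibre of refractive index $m_x$. The index depends nonlinearly on the stretch. As a function of $s$ it is piecewise constant, and it is chosen at random once and for all (Section \ref{s:medium}).

Let $E_x=I_x/m_x$ be the energy of the ray and $\sigma_x=-E_x\,\partial_rm_x/m_x$ the stress it exerts. Write $\nabla^\star p_x=p_x-p_{x-1}$. Hamilton's equations become
\begin{equation}\label{eom}
\begin{aligned}
\dot r_x&=\nabla^\star p_x,&\quad \dot p_x&=(r_{x+1}+\sigma_{x+1})-(r_x+\sigma_x),\\
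\dot s_x&=1/m_x,&\quad \dot E_x&=\sigma_x\nabla^\star p_x,
\end{aligned}
\end{equation}
where $r_x=\sigma_x=0$ for $x=0,n+1$. The derivative $\partial_sm_x$ does not appear, so \eqref{eom} makes sense for a layered medium: the ray keeps its energy when it crosses an interface. Stretch, momentum and energy are locally conserved. At $x=0,n$ we add to $\dd p_x$ the Langevin term $-\tg p_x\dd t+\sqrt{2\tg T}\,\dd w_x$, with independent Brownian motions $w_0,w_n$. There is no other noise.

\subsection*{Scaling limit}
Theorem \ref{main} says that, on the time scale $n^{3/2}(T\log_2\log n)^{1/2}$, a small deviation $V(t,u)$ of the temperature from $T$ evolves by
\begin{equation}\label{macro}
\partial_tV(t,u)=\int_0^1r(u,u')\,[V(t,u')-V(t,u)]\,\dd u'-b(u)V(t,u),
\end{equation}
where
\begin{equation}\label{kernel}
r(u,u')=\frac3{32\sqrt\pi}\sum_{l\in\mathbb Z}\Big(\frac{R^{|2l|}}{|u-u'-2l|^{5/2}}+\frac{R^{|2l-1|}}{|u+u'-2l|^{5/2}}\Big),\qquad R=\Big(\frac{1-\tg}{1+\tg}\Big)^2,
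\end{equation}
and $b(u)$ is the rate at which jumps from $u$ are absorbed by the baths. The singular term of \eqref{kernel} is the kernel of $-2^{-5/2}|\Delta|^{3/4}$. The others describe reflections.

\subsection*{Context}
The closest deterministic result is due to Canestrari, Liverani and Olla \cite{CLO}. They derive the ordinary heat equation for a pinned harmonic chain under an external chaotic force, whose speed grows like a power of $n$. In \eqref{H} there is no external force, the rays and the chain exchange energy, and all parameters are fixed. The harmonic chain with random masses is also deterministic, but its temperature profile does not evolve \cite{BHO}. To our knowledge, Theorem \ref{main} is the first derivation of a fractional heat equation from a Hamiltonian bulk dynamics with fixed parameters.

Two features of the model make the proof possible. First, a ray never turns back, as in the billiard channels of \cite{HP}. It always enters unexplored medium, so the dynamics seen from the rays is a Markov process. Second, the medium contains weak layers on arbitrarily long scales, tuned so that the viscosity of the chain diverges very slowly. The divergent part can be computed exactly. The remainder, which would call for Varadhan's non-gradient method \cite{Va}, only has to be bounded. This is the origin of the factor $\log\log n$.

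These features also mark the limits of the result. The Hamiltonian is designed for the purpose, and we prove nothing about the Fermi--Pasta--Ulam--Tsingou chain. Moreover, we work in equilibrium, that is, to first order in the temperature deviation, while \cite{KO} allows arbitrary profiles and two bath temperatures.

We borrow three ideas. The correction of the energy field by a quadratic function comes from \cite{JKO,BGJ}. The picture of long waves reflected at a thermostat comes from \cite{KORS,KOR}. The transfer of dissipation from one variable to another by a commutator is the usual device of hypocoercivity \cite{Vi}.

\subsection*{Outline of the paper.}
Section \ref{s:prel} contains the definitions and the theorem. Section \ref{s:lim} concerns the limiting equation. In Section \ref{s:ident} we formulate four propositions, from which the theorem is deduced in Section \ref{s:concl}. The basic estimates and equipartition are proved in Section \ref{s:est}. The viscosity is computed in Section \ref{s:visc}, and the bulk and boundary terms in Section \ref{s:quad}.

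\section{Preliminaries}\label{s:prel}

\subsection{The medium}\label{s:medium}
Let $\eps_0=1$ and $\eps_j=2^{-2^{j+4}}$ for $j\ge1$. Fix a smooth odd function $a$ with $0\le a'\le1$, $a'=1$ on $[-1,1]$ and $a'=0$ outside $[-2,2]$. Put
\[
a_0(r)=\tfrac18\arctan r,\qquad a_j(r)=\eps_j^{3/4}a(\eps_j^{1/4}r),\quad j\ge1 .
\]
Let $\xi_{x,j}(s)$, $s\in\bbR$, be independent stationary processes with values $\pm1$. The process $\xi_{x,j}$ changes sign at the points of a Poisson process of intensity $\eps_j^2/2$. The index is
\[
m_x(r,s)=1+\sum_{j\ge0}\xi_{x,j}(s)\,a_j(r).
\]
The interfaces are locally finite, $\frac12\le m_x\le\frac32$, and all $r$-derivatives of $m_x$ are bounded. We have $|a_j'|\le\eps_j$, and
\begin{equation}\label{aj}
a_j(r)=\eps_jr\ \text{ for }|r|\le\eps_j^{-1/4},\ j\ge1,\qquad
\sum_{j\ge1}|a_j'(r)|\le\frac{10^{-3}}{1+r^2}.
\end{equation}

\subsection{The dynamics seen from the rays}
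From now on $\xi_{x,j}$ stands for $\xi_{x,j}(s_x)$; we call it a \emph{label}. A prime on $m_x$ denotes $\partial_r$. Thus
\begin{equation}\label{sigma}
\sigma_x=-\sum_{j\ge0}\frac{\xi_{x,j}}{m_x}\,E_x\,a_j'(r_x).
\end{equation}
Since $s_x$ increases, $\omega=(r,p,E,\xi)$ is a Markov process. Set
\[
D_x=\partial_{p_x}-\partial_{p_{x-1}},\qquad Y_x=\nabla^\star p_x\,\partial_{E_x}-D_x .
\]
The generator is
\begin{equation}\label{gen}
\G=\G_0+\sum_{x=1}^n\sigma_xY_x+S,\qquad
\G_0=\sum_{x=1}^n\big(\nabla^\star p_x\,\partial_{r_x}-r_xD_x\big)+S_{\rm b},
\end{equation}
where
\[
S_{\rm b}=\tg\sum_{x=0,n}\big(T\partial_{p_x}^2-p_x\partial_{p_x}\big),\qquad
Sw=\sum_{x,j}\frac{\eps_j^2}{2m_x}\big(w(\omega^{x,j})-w(\omega)\big),
\]
and $\omega^{x,j}$ is $\omega$ with the sign of $\xi_{x,j}$ changed. The total jump rate is bounded and $\G\mathcal H_n\le2\tg T$, so there is no explosion.

The Gibbs measure $\mu$ has density proportional to $e^{-\mathcal H_n/T}\prod_xm_x$ with respect to $\dd r\,\dd p\,\dd E$ and the uniform law of the labels. The factors $m_x$ come from $\dd I_x=m_x\dd E_x$. Since $m_x$ has average one over the labels, the variables $r_x,p_x,E_x$ are independent under $\mu$. The first two are centred Gaussians of variance $T$, and $E_x$ is exponential with mean $T$. Different bonds are independent.

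With the labels frozen, the first order part of $\G-S_{\rm b}$ generates a Hamiltonian flow, which preserves $\mu$. The operators $S$ and $S_{\rm b}$ are symmetric in $L^2(\mu)$. Hence $\mu$ is stationary, and the time-reversed process is obtained by changing the sign of all momenta. We write $\bbE$ for expectation in the stationary process and $\|\cdot\|$ for the norm of $L^2(\mu)$.

The energy $h_x=\frac12p_x^2+\frac12r_x^2+E_x$ has mean $2T$ and variance $2T^2$. For $1\le x<n$,
\begin{equation}\label{current}
\G h_x=j_{x-1}-j_x,\qquad j_x=-p_x(r_{x+1}+\sigma_{x+1}).
\end{equation}

\subsection{Fractional diffusion equation with boundary conditions}
We write $\langle\cdot,\cdot\rangle$ for the scalar product of $L^2[0,1]$, and $\|\cdot\|_2$ for $L^2$ norms with respect to Lebesgue measure. Let
\[
\rho=\frac{1-\tg}{1+\tg},\qquad R=\rho^2,\qquad \varkappa=\frac{1-R}{1+R}=\frac{2\tg}{1+\tg^2}.
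\]
For $k\ne0$ and $V\in L^2[0,1]$, let $W=P_kV$ solve the Robin problem
\begin{equation}\label{robin}
k^4W-W''=k^4V,\qquad W'(0)=\varkappa k^2W(0),\quad W'(1)=-\varkappa k^2W(1).
\end{equation}
The operator $P_k$ is self-adjoint and $0\le P_k\le1$. The form
\[
\mathcal E(V)=\frac1{4\pi}\int_{\bbR}k^2\,\langle V-P_kV,V\rangle\,\dd k
\]
is an increasing limit of bounded forms, so it is closed. Let $\A\ge0$ be the associated self-adjoint operator.

\subsection{The macroscopic limit of the energy}
For $g\in C[0,1]$ let
\[
\sh(g)=\frac1{\sqrt n}\sum_{x=1}^ng\Big(\frac xn\Big)(h_x-2T),\qquad
\sE(g)=\frac1{\sqrt n}\sum_{x=1}^ng\Big(\frac xn\Big)(E_x-T).
\]

\begin{theorem}\label{main}
Let $T,\tg>0$ and $\tau_n=n^{3/2}(T\log_2\log n)^{1/2}$. For all $f,g\in C[0,1]$,
\begin{equation}\label{limit}
\lim_{n\to\infty}\bbE\big[\sh(f)(\omega_0)\,\sh(g)(\omega_{\tau_nt})\big]=2T^2\,\langle f,e^{-t\A}g\rangle,
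\end{equation}
uniformly for $t$ in compact subsets of $[0,\infty)$.
\end{theorem}

\begin{remark}\rm
Start the chain from the local Gibbs state with temperature $T+\delta f(x/n)$ at the sites $x\ge1$. The derivative at $\delta=0$ of the mean of $n^{-1}\sum g(x/n)h_x$ is $T^{-2}$ times the expectation in \eqref{limit}. So, to first order in $\delta$, the temperature profile converges to $T+\delta e^{-t\A}f$.
\end{remark}

\begin{remark}\rm
The theorem can be read as a statement about almost every fixed medium. Give the initial state the law proportional to $e^{-\mathcal H_n/T}$, with all $s_x$ restricted to $[0,s_*]$. By the multiparameter ergodic theorem, as $s_*\to\infty$ the correlation in that medium converges almost surely to the expectation in \eqref{limit}.
\end{remark}

\section{Some remarks about the limiting equation}\label{s:lim}

For fixed $k$ we shall use the transport problem
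\begin{equation}\label{transport}
\pm\partial_u\Psi^\pm+k^2\Psi^\pm=\Theta^\pm,\qquad
\Psi^+(0)=R\,\Psi^-(0),\quad\Psi^-(1)=R\,\Psi^+(1).
\end{equation}
The signs $+$ and $-$ refer to waves moving to the left and to the right. As $R<1$, there is a unique solution for every $k\in\bbR$. It is obtained by integration along the reflected characteristics, which gives
\begin{equation}\label{supb}
|\Psi^\pm|\le C(1+k^2)^{-1}\max_\pm\sup_u|\Theta^\pm| .
\end{equation}
Let $\Phi_k^\pm V$ be the solution with $\Theta^\pm=k^2V$. Adding and subtracting the two equations, we find
\begin{equation}\label{Phi}
\Phi_k^\pm V=W\mp k^{-2}W',\qquad W=P_kV .
\end{equation}

\begin{lemma}\label{l:form}
\begin{itemize}
\item[i)] $C_c^\infty(0,1)$ is dense in the domain of $\mathcal E$, for the form norm.
\item[ii)] If $\varphi\in C_c^\infty(0,1)$, then $\A\varphi=\frac1{4\pi}\int k^2(\varphi-P_k\varphi)\,\dd k$, and the integral converges uniformly on $[0,1]$.
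\item[iii)] If $\int k^2\sum_\pm\|V-\Phi_k^\pm V\|_2^2\,\dd k<\infty$, then $\mathcal E(V)<\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
The quantity $\langle V-P_kV,V\rangle$ is the minimum over $W\in H^1$ of
\begin{equation}\label{Kf}
\|V-W\|_2^2+k^{-4}\|W'\|_2^2+\varkappa k^{-2}\big(W(0)^2+W(1)^2\big),
\end{equation}
attained at $P_kV$. Let $|k|\ge1$. Subtracting $W(0)(1-k^2u)_++W(1)(1-k^2(1-u))_+$ from $W$ multiplies \eqref{Kf} by at most a constant. So the minimum is comparable with the minimum over $H^1_0$. The latter is $\langle V,|\Delta_D|(k^4+|\Delta_D|)^{-1}V\rangle$, where $\Delta_D$ is the Dirichlet Laplacian. Integrating in $k$, we see that $\mathcal E(V)+\|V\|_2^2$ is comparable with $\||\Delta_D|^{3/8}V\|_2^2$. This gives i).

Part ii) follows from $\varphi-P_k\varphi=-k^{-4}P_k\varphi''$ and the maximum principle.

For iii) let $W=P_kV$ and $U=k^{-2}W'$. By \eqref{Phi}, the hypothesis says that $\|V-W\|_2^2+\|U\|_2^2$ is integrable against $k^2\dd k$. We have $U'=k^2(W-V)$, and $|U|=\varkappa|W|$ at the endpoints. For $|k|\ge1$ and $v=0,1$,
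\[
U(v)^2\le\|U\|_2^2+2\|U\|_2\|U'\|_2\le2k^2\big(\|U\|_2^2+\|V-W\|_2^2\big).
\]
So the last term of \eqref{Kf} is bounded by a multiple of the first two.
\end{proof}

By the method of images, $P_k$ has kernel $\frac{k^2}2\sum R^Ne^{-k^2d}$. The sum runs over the images of $u'$; $d$ is the distance from $u$ to the image, and $N$ is the number of reflections. Since $\frac1{8\pi}\int k^4e^{-k^2d}\dd k=\frac3{32\sqrt\pi}d^{-5/2}$, the equation $\partial_tV=-\A V$ is \eqref{macro}--\eqref{kernel}, with $b=\frac1{4\pi}\int k^2(1-P_k1)\,\dd k$.

\begin{remark}\rm
The operator in \cite[Section 3]{KO} has the same structure, with the Robin coefficient $2\tg$ in place of $\varkappa$. The two coefficients agree to first order as $\tg\to0$. Ours tends to zero as $\tg\to\infty$, when the end atom is effectively clamped. In our proof it is determined by the springs and the thermostat alone, see \eqref{G0Z}, so we would expect it for the momentum exchange chain too. We do not prove this, and no result of \cite{KO} is used below.
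\end{remark}

\section{Limit identification. Formulation of the results}\label{s:ident}

\subsection{Scales and negligible terms}
Let
\[
\J=\{j\ge1:\ n^{-1/100}\le\eps_j\le(\log n)^{-4}\},\qquad \nu=|\J|,\qquad L=(T\nu n)^{1/2},\qquad \la=\frac1{nL}.
\]
The viscosity will turn out to be $T\nu$, and $L$ is the wavelength of the sound waves that just cross the chain. From the definition of $\eps_j$,
\begin{equation}\label{count}
\nu\sim\log_2\log n,\qquad \#\{j\notin\J:\ \eps_j\ge n^{-2}\}=o(\nu).
\end{equation}
In particular $\la\tau_n\to1$ and $\la=n^{-3/2+o(1)}$.

Fix $f\in C[0,1]$ and $\theta>0$. For $\phi\in L^2(\mu)$ define
\[
\Lambda(\phi)=\la\int_0^\infty e^{-\theta\la t}\,\bbE\big[\sh(f)(\omega_0)\,\phi(\omega_t)\big]\,\dd t .
\]
It vanishes on constants, and we work modulo constants throughout. We say that $\phi$ is \emph{negligible} if $\Lambda(\phi)=o(\la)$, and we write $\phi\equiv\phi'$ if $\phi-\phi'$ is negligible.

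Call a function \emph{regular} if it is smooth in $(r,p,E)$ and each derivative has polynomial growth, uniformly in the labels. Let $\|\cdot\|_{-1}$ be the norm dual to the Dirichlet form of $S+S_{\rm b}$. Then, for regular $w$,
\begin{equation}\label{three}
\begin{gathered}
|\Lambda(\phi)|\le C\|\phi\|,\qquad |\Lambda(\phi)|\le C\sqrt\la\,\|\phi\|_{-1},\\
\Lambda(\G w)=\la\big(\theta\Lambda(w)-\bbE[\sh(f)w]\big).
\end{gathered}
\end{equation}
The first bound is Cauchy--Schwarz and the last identity is Dynkin's formula. The second bound follows, after an integration by parts in $t$, from the Kipnis--Varadhan inequality $\bbE(\int_0^t\phi(\omega_s)\dd s)^2\le Ct\|\phi\|_{-1}^2$; see \cite[Chapter 2]{KLO}. (For $\phi=(S+S_{\rm b})w$ with $w$ regular, add the forward and backward Dynkin martingales of $w$. Regular functions are a core for $S+S_{\rm b}$.) In particular,
\begin{equation}\label{cob}
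\G w\equiv0\quad\text{whenever }\|w\|\to0 .
\end{equation}

\subsection{Quadratic forms}
A \emph{symbol} is a smooth real function $\Psi(z,k)$ that is even in $k$ and vanishes for $|k|>2\nu^2$. It may depend on $n$, but each of its derivatives must be bounded by a constant times a power of $\nu$. It is \emph{interior} if its support in $z$ lies in a fixed compact subset of $(0,1)$. Its kernel is
\[
K_\Psi(i,i')=\frac1{2\pi\sqrt n\,L}\int\Psi\Big(\frac{i+i'}{4n},k\Big)\cos\frac{k(i-i')}{2L}\,\dd k .
\]
Let $\eta_{2x}=p_x$ and $\eta_{2x-1}=r_x$. For a pair $\Theta=(\Theta^+,\Theta^-)$ of interior symbols define
\[
\W(\Theta)=\sum_{i,i'=0}^{2n}\big[K_{\Theta^+}(i,i')+(-1)^{i+i'}K_{\Theta^-}(i,i')\big]\eta_i\eta_{i'} .
\]
This tests the Wigner distribution of the long waves. For any pair of functions $\Psi^\pm(u,k)$ we also put
\[
\mathcal I\Psi(u)=\frac1\pi\int k^2\big(\Psi^++\Psi^-\big)(u,k)\,\dd k .
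\]
Fix a smooth even function $\chi$, with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$.

\begin{proposition}[The current]\label{p:cur}
If $\varphi\in C_c^\infty(0,1)$ and $\Theta^\pm=\mp\frac14\varphi'(u)\chi(k/\nu^2)$, then $\G\sh(\varphi)\equiv n^{-1}\W(\Theta)$.
\end{proposition}

\begin{proposition}[Transport and reflection]\label{p:tr}
Let $\Theta^\pm$ be interior symbols, bounded uniformly in $n$, and let $\Psi$ solve \eqref{transport}. Then $n^{-1}\W(\Theta)\equiv\la\,\sE(\mathcal I\Psi)$.
\end{proposition}

\begin{proposition}[Dissipation bound]\label{p:diss}
There is a constant $C$ such that, for all interior symbols $\Theta^\pm$ that do not depend on $n$,
\[
\limsup_{n\to\infty}\la^{-1}\big|\Lambda\big(n^{-1}\W(k^2\Theta)-\la\,\sE(\mathcal I\Theta)\big)\big|\le C\|k\Theta\|_2 .
\]
\end{proposition}

\begin{proposition}[Equipartition]\label{p:eq}
For $g\in C[0,1]$ we have $\Lambda\big(\sE(g)-\frac12\sh(g)\big)\to0$.
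\end{proposition}

\section{Compactness and conclusion of the proof of Theorem \ref{main}}\label{s:concl}

By \eqref{three}, $|\Lambda(\sh(g))|^2\le Cn^{-1}\sum g(x/n)^2$. So any subsequence has a further subsequence along which
\[
\Lambda(\sh(g))\to2T^2\langle V,g\rangle\quad\text{for all }g\in C[0,1],
\]
with some $V\in L^2[0,1]$. By Proposition \ref{p:eq}, $\Lambda(\sE(g_n))\to T^2\langle V,g\rangle$ whenever $g_n\to g$ uniformly. We show that $V=(\theta+\A)^{-1}f$.

\subsection{The equation}
Let $\varphi\in C_c^\infty(0,1)$, and let $\Theta$ be as in Proposition \ref{p:cur}. The solution of \eqref{transport} is $\Psi^\pm=\frac14\chi(k/\nu^2)(\Phi_k^\pm\varphi-\varphi)$. By \eqref{Phi} and Lemma \ref{l:form} ii),
\[
\mathcal I\Psi=\frac1{2\pi}\int\chi(k/\nu^2)\,k^2(P_k\varphi-\varphi)\,\dd k\longrightarrow-2\A\varphi
\]
uniformly. Propositions \ref{p:cur} and \ref{p:tr} give $\la^{-1}\Lambda(\G\sh(\varphi))\to-2T^2\langle V,\A\varphi\rangle$. The last identity in \eqref{three} now yields
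\begin{equation}\label{weak}
\theta\langle V,\varphi\rangle+\langle V,\A\varphi\rangle=\langle f,\varphi\rangle,\qquad\varphi\in C_c^\infty(0,1).
\end{equation}

\subsection{The boundary condition}
Let $\Theta^\pm$ be interior symbols that do not depend on $n$, and let $\Psi$ solve \eqref{transport} with right-hand side $k^2\Theta^\pm$. Propositions \ref{p:tr} and \ref{p:diss} give
\[
|\langle V,\mathcal I\Theta-\mathcal I\Psi\rangle|\le C\|k\Theta\|_2 .
\]
An integration by parts shows that $\sum_\pm\langle V,\Psi^\pm\rangle=\sum_\pm\langle\Phi_k^\mp V,\Theta^\pm\rangle$; the boundary terms cancel by \eqref{transport}. Therefore
\[
\Big|\int k^2\sum_\pm\langle V-\Phi_k^\mp V,\Theta^\pm\rangle\,\dd k\Big|\le C\|k\Theta\|_2 .
\]
Such $\Theta$ are dense among the pairs in $L^2(k^2\dd k\,\dd u)$ that are even in $k$. By Lemma \ref{l:form} iii), $\mathcal E(V)<\infty$. By Lemma \ref{l:form} i), equation \eqref{weak} extends to the domain of $\mathcal E$, and so $V=(\theta+\A)^{-1}f$.

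\subsection{The end of the proof}
The function $C_n(t)=\bbE[\sh(f)(\omega_0)\sh(f)(\omega_{|t|/\la})]$ is the Fourier transform of a symmetric finite measure. We have shown that its Laplace transform converges, for every $\theta>0$, to that of $C(t)=2T^2\langle f,e^{-|t|\A}f\rangle$. Also $C_n(0)\to C(0)$. Hence the measures converge weakly, and $C_n\to C$ locally uniformly. Since $\la\tau_n\to1$, this is \eqref{limit} for $g=f$. By time reversal the expectation in \eqref{limit} is symmetric in $f$ and $g$, so the general case follows by polarization.\qed

\section{Basic estimates and equipartition}\label{s:est}

\subsection{Terms controlled by the medium or by the baths}
Let $\Pi_{x,j}$ be the conditional expectation under $\mu$ given all variables except $\xi_{x,j}$. If $F$ does not depend on $\xi_{x,j}$, then $\Pi_{x,j}(\xi_{x,j}F/m_x)=0$. The two-state chain of the label $\xi_{x,j}$ has spectral gap at least $\eps_j^2/2$. So \eqref{three} gives
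\begin{equation}\label{gap}
\Big|\Lambda\Big(\sum_{x,j}F_{x,j}\Big)\Big|\le C\sqrt\la\Big(\sum_{x,j}\eps_j^{-2}\|F_{x,j}\|^2\Big)^{1/2}\quad\text{if }\Pi_{x,j}F_{x,j}=0\text{ for all }x,j.
\end{equation}
In the same way, the gap of $S_{\rm b}$ gives
\begin{equation}\label{bath}
|\Lambda(p_0\ell)|+|\Lambda(p_n\ell)|\le C\sqrt\la\,\|\ell\|\quad\text{if }\ell\text{ is linear in }(r,p).
\end{equation}
For a family $F=(F_x)$ we write $|F|^2=\sum_x\|F_x\|^2$.

\begin{lemma}\label{l:S}
Let $B$ be a set of indices and $N_B=1+\#\{j\in B:\eps_j\ge n^{-2}\}$. Suppose that $F_{x,j}$ does not depend on $\xi_{x,j}$ and that $\sum_x\|F_{x,j}\|^2\le\eps_j^2M^2$ for $j\in B$. Then
\[
\Big|\Lambda\Big(\sum_x\sum_{j\in B}\frac{\xi_{x,j}}{m_x}F_{x,j}\Big)\Big|\le CM\sqrt{\la N_B}\le CM\sqrt{\la\nu}.
\]
In particular, if $F_x$ does not depend on the labels of the bond $x$, then
\begin{equation}\label{sig}
\Big|\Lambda\Big(\sum_x\sigma_xF_x\Big)\Big|\le C\sqrt{\la\nu}\,|EF|,\qquad (EF)_x=E_xF_x .
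\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{gap} to the terms with $\eps_j\ge n^{-2}$. By the triangle inequality, the others have total $L^2$ norm at most $CMn^{-3/2}\le CM\sqrt\la$. Then use \eqref{count} and \eqref{sigma}.
\end{proof}

The next lemma transfers the dissipation from the label $\xi_{x,0}$ to the vector field $Y_x$. A family $(\alpha_x)$ of regular functions is \emph{local} if $\alpha_x$ depends only on the sites within a fixed distance of $x$, and its polynomial bounds are uniform in $x$ and $n$.

\begin{lemma}\label{l:H}
If $(\alpha_x)$ is local and each $\ell_x$ is an affine function of $(r,p)$, then
\[
\Big|\Lambda\Big(\sum_xY_x(E_x\alpha_x\ell_x)\Big)\Big|\le C\sqrt\la\,|\ell|,
\]
where $C$ depends on the range and the bounds of $\alpha$.
\end{lemma}

\begin{proof}
We use repeatedly that $\ell_x$, $\G_0\ell_x$, $D_y\ell_x$ and $\sum_{y\neq x}\sigma_yD_y\ell_x$ have $L^4$ norms at most $C\|\ell_x\|$. For the last one, note that the $\sigma_y$ are independent and centred, with finite moments.

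The operator $\Pi_{x,0}$ commutes with $Y_x$. So, by \eqref{gap}, we may replace $\alpha_x$ by $\Pi_{x,0}\alpha_x$, and assume that it does not depend on $\xi_{x,0}$. Let $\bar m_x=m_x-\xi_{x,0}a_0(r_x)$ and
\[
\varpi_x=\Pi_{x,0}\frac{\xi_{x,0}m_x'}{m_x^2}=\frac{a_0'\bar m_x-a_0\bar m_x'}{\bar m_x(\bar m_x^2-a_0^2)} .
\]
By \eqref{aj}, $\varpi_x\ge c/(1+r_x^2)$, so the family $1/\varpi_x$ is local. Put $F_x=\alpha_x\ell_x/\varpi_x$ and $w=\sum_x\xi_{x,0}F_x/m_x$. From $\sigma_x=-E_xm_x'/m_x$ and $Y_xE_x=\nabla^\star p_x$ we get
\[
\G w=Sw+\sum_x\frac{\xi_{x,0}}{m_x}\Big(\G_0+\sum_{y\ne x}\sigma_yY_y\Big)F_x-\sum_x\frac{\xi_{x,0}m_x'}{m_x^2}\,Y_x(E_xF_x).
\]
We bound the value of $\Lambda$ on each term.
\begin{itemize}
\item $\|w\|\le C\sqrt n\,|\ell|$, so $|\Lambda(\G w)|\le C\la\sqrt n\,|\ell|\le C\sqrt\la\,|\ell|$.
\item A change of one label affects boundedly many terms of $w$, and $\sum\eps_j^2<\infty$. Hence $\|Sw\|_{-1}^2\le-\bbE[wSw]\le C|\ell|^2$.
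\item In the first sum, the term with index $x$ is annihilated by $\Pi_{x,0}$. So \eqref{gap} bounds the sum by $C\sqrt\la\,|\ell|$.
\item By \eqref{gap} again, we may replace $\xi_{x,0}m_x'/m_x^2$ by $\varpi_x$ in the last sum, at the same cost.
\end{itemize}
Since $\varpi_xY_x(E_xF_x)=Y_x(E_x\alpha_x\ell_x)$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{p:eq}}
By the first bound in \eqref{three}, we may assume $g\in C_c^\infty(0,1)$. Write $[\phi]=n^{-1/2}\sum_xg(x/n)\phi_x$. We have
\[
E_x-\tfrac12h_x=\tfrac12(E_x-p_x^2)+\tfrac14(p_x^2-r_x^2).
\]
Fix an integer $b$. Let $\bar p_x=b^{-1}\sum_{i=1}^bp_{x-i}$, and define $\bar r_x$ likewise. The functions $[p\bar p]$ and $[r\bar r]$ have norms $O(b^{-1/2})$.

The identities
\[
Y_x(E_xp_x)=p_x^2-p_xp_{x-1}-E_x,\qquad Y_y(E_yp_x)=p_x\nabla^\star p_y\quad(y<x)
\]
express $p_x^2-E_x-p_x\bar p_x$ as a combination of terms $Y_y(E_yp_x)$ with $x-b<y\le x$. Lemma \ref{l:H}, with constant functions $\ell_x$, gives $|\Lambda([p^2-E])|\le C_b\sqrt\la+Cb^{-1/2}$.

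Next, let $w=[\phi]$ with $\phi_x=p_x\sum_{i=0}^{b-1}(1-i/b)r_{x-i}$. Summation by parts shows that
\[
\G_0w=[p^2-r^2]-[p\bar p]+[r\bar r]
\]
up to an error of norm at most $C_b/n$. Also $\G_0w=\G w+\sum_x\sigma_xD_xw$, so $|\Lambda(\G_0w)|\le C_b\sqrt{\la\nu}$ by \eqref{three} and \eqref{sig}. Let $n\to\infty$ and then $b\to\infty$.\qed

\section{The viscosity}\label{s:visc}

The following lemma replaces the stress of the rays by a friction and an emission term. Each of the components $j\in\J$ contributes the same amount.

\begin{lemma}\label{l:FD}
Let each $\ell_x$ be linear in $(r,p)$, and suppose that
\begin{equation}\label{hyp}
|\ell|^2\le C\la/\nu,\qquad |\G_0\ell|^2+\sum_{x,y}(D_y\ell_x)^2\le n^{-2}.
\end{equation}
Then
\[
-\sum_x\sigma_x\ell_x\equiv T\nu\sum_x\big(r_x\,\G_0\ell_x+E_x\,D_x\ell_x\big).
\]
\end{lemma}

\begin{proof}
If $j\in\J$, then $a_j(r)=\eps_jr$ for $|r|\le\log n$, by \eqref{aj}. The event $\max_x|r_x|>\log n$ has probability smaller than any power of $n$. So below we may replace $a_j(r_x)$ by $\eps_jr_x$, and $a_j'(r_x)$ by $\eps_j$, for $j\in\J$.

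\emph{Step 1. The other components.} By Lemma \ref{l:S} and \eqref{count}, the terms $j\notin\J$ of \eqref{sigma} contribute $o(\sqrt{\la\nu})\,|\ell|=o(\la)$. Hence
\[
-\sum_x\sigma_x\ell_x\equiv\sum_xg_xE_x\ell_x,\qquad g_x=\sum_{j\in\J}\eps_j\frac{\xi_{x,j}}{m_x}.
\]

\emph{Step 2. Replacing $E_x$ by $T$.} Fix $b$, and let $\bar E_x$ be the average of $E_y$ over $b$ consecutive bonds that include $x$. Lemma \ref{l:S} gives
\[
\Big|\Lambda\Big(\sum_xg_x(\bar E_x-T)\ell_x\Big)\Big|\le C\sqrt{\la\nu}\,b^{-1/2}|\ell|\le C\la b^{-1/2}.
\]
A direct computation shows that
\[
E_{y+1}-E_y=Y_{y+1}(E_{y+1}\nabla^\star p_y)-Y_y(E_y\nabla^\star p_{y+1}).
\]
So $E_x-\bar E_x$ is a sum of $O(b)$ terms $Y_y(E_y\alpha)$, where $|y-x|\le b$ and $\alpha$ is linear in the momenta near $y$. For each such term,
\[
g_x\ell_x\,Y_y(E_y\alpha)=Y_y(E_y\alpha g_x\ell_x)+g_xE_y\alpha\,D_y\ell_x .
\]
Sum over $x$. The family $(g_x)$ is local, so by Lemma \ref{l:H} the first terms contribute at most $C_b\sqrt\la\,|\ell|\le C_b\la/\sqrt\nu$. By Lemma \ref{l:S} the second terms contribute at most $C_b\sqrt{\la\nu}/n$. Both bounds are $o(\la)$. Since $b$ is arbitrary, $\sum g_xE_x\ell_x\equiv T\sum g_x\ell_x$.

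\emph{Step 3. A corrector.} Let $G_x=T\sum_{j\in\J}\xi_{x,j}/\eps_j$. Since $\G\xi_{x,j}=-\eps_j^2\xi_{x,j}/m_x$, we have $\G G_x=-Tg_x$. Moreover $|G_x|\le T\nu n^{1/100}$, so $\|\sum G_x\ell_x\|\le C\nu n^{1/100}\sqrt n\,|\ell|\to0$. By \eqref{cob},
\begin{equation}\label{two}
T\sum_xg_x\ell_x\equiv\sum_xG_x\,\G_0\ell_x-\sum_{x,y}G_x\sigma_y\,D_y\ell_x .
\end{equation}

\emph{Step 4. The two sums in \eqref{two}.} We drop the index $x$ in the identities
\[
\xi_j=\frac{\xi_j}m(m-\xi_ja_j)+\frac{a_j}m,\qquad \frac1m=1-\sum_i\frac{\xi_i}m\,a_i .
\]
The factor $m-\xi_ja_j$ does not depend on $\xi_j$. Insert the first identity into $\sum G_x\G_0\ell_x$. By \eqref{gap} and \eqref{hyp}, its first term contributes at most
\begin{equation}\label{small}
C\sqrt\la\Big(n^{-2}\sum_{j\in\J}\eps_j^{-4}\Big)^{1/2}=o(\la).
\end{equation}
Its second term gives $T\nu\sum r_x\G_0\ell_x/m_x$. We may remove the factor $1/m_x$, by the second identity, the bound $|a_i|\le\eps_i|r|$, and Lemma \ref{l:S} with $M=C\nu/n$.

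In the double sum, the terms $x\ne y$ give $\sum_y\sigma_yF_y$ with $F_y=\sum_{x\ne y}G_xD_y\ell_x$. The $G_x$ are independent. They are centred, because $\bbE\xi_{x,j}=\bbE a_j(r_x)=0$. So $|EF|\le C\nu n^{1/100}/n$, and these terms are negligible by \eqref{sig}. For $x=y$ we write
\[
-G\sigma=TE\sum_{j\in\J}\frac1{\eps_j}\Big(\frac{a_j'}m+\frac{\xi_j}m\sum_{i\ne j}\xi_ia_i'\Big).
\]
The second term in the bracket is bounded as in \eqref{small}. The first gives $T\nu\sum E_xD_x\ell_x/m_x$, and $1/m_x$ is removed as before.
\end{proof}

\section{The asymptotics of the bulk and boundary terms}\label{s:quad}

\subsection{Unfolding at the left end}
For $F:\mathbb Z\to\bbR$ let
\[
Z(F)=\sum_{i=0}^{2n}\big(\rho F(i)+(-1)^iF(-i)\big)\eta_i=:\sum_{|i|\le2n}F(i)\,\tilde\eta_i ,
\]
and let $\delta F(i)=F(i+1)-F(i-1)$. The harmonic part of the dynamics reads $\dot\eta_i=\eta_{i+1}-\eta_{i-1}$, and $\tg(1+\rho)=1-\rho$. Hence, if $F$ vanishes for $|i|\ge2n-1$,
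\begin{equation}\label{G0Z}
\G_0Z(F)=-Z(\delta F)+\big[F(1)-\rho F(-1)-(1-\rho)F(0)\big]p_0 .
\end{equation}
The bracket vanishes on constants; this is what fixes the value of $\rho$. We also have
\begin{equation}\label{DZ}
D_xZ(F)=\rho\,\delta F(2x-1)-\delta F(1-2x),\qquad \sum_xr_xD_xZ(F)=Z(\mathbf 1_{\rm odd}\,\delta F).
\end{equation}
For a symbol $\Psi$ whose support in $z$ lies in a fixed compact subset of $(-1,1)$, define
\[
\Q(\Psi)=\sum_{i,i'}K_\Psi(i,i')\,\tilde\eta_i\tilde\eta_{i'} .
\]

\begin{lemma}\label{l:chart}
Let $\Psi$ be such a symbol, with $\|k\Psi\|_2$ bounded in $n$, and let $\ell_x=D_x\Q(\Psi)$. Then $\|\Q(\Psi)\|\to0$ and
\begin{align}
|\ell|^2&\le C(\la/\nu)\big(\|k\Psi\|_2^2+o(1)\big),\label{c0}\\
\G_0\Q(\Psi)&\equiv-n^{-1}\Q(\partial_z\Psi),\label{c1}\\
-\sum_x\sigma_x\ell_x&\equiv-n^{-1}\Q(k^2\Psi)+\la\,\sE\Big(\frac1\pi\int k^2\big(R\Psi(u,k)+\Psi(-u,k)\big)\dd k\Big).\label{c2}
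\end{align}
\end{lemma}

\begin{proof}
Write $K=K_\Psi$, viewed as a smooth function of two real variables. In the sizes below we omit factors $n^{o(1)}$. The kernel is of size $n^{-1}$ and decays faster than any power of $|i-i'|/L$. So the terms with $|i|$ or $|i'|$ close to $2n$, or larger, can be ignored. Its Hilbert--Schmidt norm is at most $n^{-1/4}$, and each row has $\ell^2$ norm at most $n^{-3/4}$. Each derivative gains a factor $n^{-1/2}$. Moreover,
\begin{equation}\label{der}
(\partial_i+\partial_{i'})K=\frac1{2n}K_{\partial_z\Psi},\qquad(\partial_i-\partial_{i'})^2K=-L^{-2}K_{k^2\Psi}.
\end{equation}
The standard deviation of a quadratic form in $\tilde\eta$ is at most a constant times the Hilbert--Schmidt norm of its kernel. So $\|\Q(\Psi)\|\to0$, and two kinds of errors are negligible:
\begin{itemize}
\item[a)] forms whose kernel has the size of a third derivative of $K$, since their norm is at most $n^{-7/4}$;
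\item[b)] products $p_0\ell'$ with $\ell'$ linear and $\|\ell'\|\le n^{-5/4}$, by \eqref{bath}.
\end{itemize}

By \eqref{DZ}, $|\ell|^2\le C\sum_{i,i'}(K(i+1,i')-K(i-1,i'))^2$. Comparing the sum with an integral and using Plancherel's identity, we get \eqref{c0}, because $L^{-3}=\la/(T\nu)$. By \eqref{G0Z} and \eqref{DZ}, $|\G_0\ell|^2$ and $\sum(D_y\ell_x)^2$ involve second differences of $K$, and are at most $n^{-5/2}$. So \eqref{hyp} holds.

Modulo constants, $\G_0$ acts on quadratic forms as a derivation. By \eqref{G0Z}, $\G_0\Q(\Psi)$ is the form with kernel $-2(\partial_i+\partial_{i'})K$, up to errors a) and b). With \eqref{der}, this proves \eqref{c1}.

We now evaluate the two terms of Lemma \ref{l:FD}. By \eqref{G0Z} and \eqref{DZ}, up to errors a) and b), $\sum r_x\G_0\ell_x$ is the form with kernel
\[
-4\big(1-(-1)^i\big)\partial_i\partial_{i'}K .
\]
By \eqref{der}, $4\partial_i\partial_{i'}K=L^{-2}K_{k^2\Psi}+(4n^2)^{-1}K_{\partial_z^2\Psi}$, and the last term is negligible. Since $T\nu=L^2/n$,
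\[
T\nu\sum_xr_x\G_0\ell_x\equiv-\frac1n\Q(k^2\Psi)+\frac1n\sum_{i,i'}(-1)^iK_{k^2\Psi}(i,i')\,\tilde\eta_i\tilde\eta_{i'} .
\]
The last sum couples waves moving in opposite directions. To remove it, let
\[
w=\frac{T\nu}2\sum_{i,i'}(-1)^i\big[(\partial_i-\partial_{i'})K\big]\tilde\eta_i\tilde\eta_{i'} .
\]
The factor $(-1)^i$ changes the sign of the derivative in $i$ that comes from \eqref{G0Z}. So, by \eqref{der}, $-\G_0w$ equals that last term up to errors a) and b). Also $(\sum_x\|D_xw\|^2)^{1/2}\le n^{-5/4}$, so $\G_0w\equiv\G w$ by \eqref{sig}. Finally $\G w\equiv0$ by \eqref{cob}.

For the emission term, put $i_x=2x-1$. By \eqref{DZ} and \eqref{der},
\[
T\nu\,D_x\ell_x=\frac2n\Big[R\,K_{k^2\Psi}(i_x,i_x)+K_{k^2\Psi}(-i_x,-i_x)-2\rho\,K_{k^2\Psi}(i_x,-i_x)\Big]+O(n^{-5/2}).
\]
The first two terms equal $\frac\la{\pi\sqrt n}\int k^2(R\Psi(\frac xn,k)+\Psi(-\frac xn,k))\,\dd k$, up to $O(n^{-3})$. The third is of size $n^{-2}$ and decays rapidly for $x\gg L$. The $E_x$ are independent, so the third term and the errors contribute a function with standard deviation at most $n^{-7/4}$. This proves \eqref{c2}.
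\end{proof}

Replacing $\eta_i$ by $(-1)^i\eta_{2n-i}$ gives forms $\Q'(\Psi)$ adapted to the right end. This substitution preserves $\G_0$ and $\sum r_xD_x$. So Lemma \ref{l:chart} holds for $\Q'$, with $1-u$ in place of $u$. To a pair of symbols $(\Psi_0,\Psi_1)$ we associate
\begin{equation}\label{phys}
\Psi^+(u)=R\Psi_0(u)+\Psi_1(u-1),\qquad\Psi^-(u)=\Psi_0(-u)+R\Psi_1(1-u).
\end{equation}
Under this correspondence $\partial_z$ becomes $\pm\partial_u$, and the emission terms in \eqref{c2} add up to $\la\,\sE(\mathcal I\Psi)$. If $\Psi_0$ and $\Psi_1$ vanish in a fixed neighbourhood of $z=0$, then
\begin{equation}\label{QW}
\Q(\Psi_0)+\Q'(\Psi_1)=\W(\Psi^+,\Psi^-)
\end{equation}
up to an error smaller than any power of $n$. Every pair of interior symbols arises in this way, from $\Psi_0$ and $\Psi_1$ supported in $z<0$.

\subsection{Proof of Proposition \ref{p:diss}}
Represent $\Theta$ as just described. By \eqref{c2} and \eqref{QW}, the function in the statement is, up to a negligible term, a sum of two expressions $\sum_x\sigma_x\ell_x$. By \eqref{sig} and \eqref{c0}, the value of $\Lambda$ on each of them is at most $C\la(\|k\Theta\|_2+o(1))$.\qed

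\subsection{Proof of Proposition \ref{p:tr}}
Choose $d\in(0,1/4)$ so that $\Theta^\pm$ vanish within distance $2d$ of the endpoints. Let $\zeta\in C_c^\infty(-2d,2d)$ be even and equal to $1$ on $[-d,d]$. For $u\le2d$, equation \eqref{transport} gives
\[
\Psi^-(u,k)=\Psi^-(0,k)\,e^{k^2u},\qquad\Psi^+(u,k)=R\,\Psi^-(0,k)\,e^{-k^2u}.
\]
So the pair $\zeta\Psi^\pm$ corresponds under \eqref{phys} to $\Psi_0=\zeta(z)\Psi^-(0,k)e^{-k^2z}$ and $\Psi_1=0$. This $\Psi_0$ is a symbol: for $z<0$ it equals $\zeta(z)\Psi^-(-z,k)$, and the derivatives of $\Psi^\pm$ are bounded by powers of $\nu$. The same construction applies at the right end, and what remains of $\Psi^\pm$ is interior.

We have thus represented $\Psi^\pm$ by two symbols $\Psi_0,\Psi_1$. By \eqref{supb}, $\|k\Psi_0\|_2$ and $\|k\Psi_1\|_2$ are bounded. The symbols $(\partial_z+k^2)\Psi_0$ and $(\partial_z+k^2)\Psi_1$ vanish near $z=0$, and by \eqref{transport} they represent $\Theta$. Let $w=\Q(\Psi_0)+\Q'(\Psi_1)$. By \eqref{cob}, Lemma \ref{l:chart} and \eqref{QW},
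\[
0\equiv\G w=\G_0w-\sum_x\sigma_xD_xw\equiv-\frac1n\W(\Theta)+\la\,\sE(\mathcal I\Psi).
\]
This is the claim.\qed

\subsection{Proof of Proposition \ref{p:cur}}
By \eqref{current},
\[
\G\sh(\varphi)=-\frac1{\sqrt n}\sum_y\Big[\varphi\Big(\frac yn\Big)-\varphi\Big(\frac{y-1}n\Big)\Big]p_{y-1}(r_y+\sigma_y).
\]
By \eqref{sig}, the terms with $\sigma_y$ contribute at most $C\sqrt{\la\nu}/n=o(\la)$.

Let $L'=L/\nu^2$ and $\check\chi(v)=\frac1{2\pi}\int\chi(k)\cos(kv)\,\dd k$. From the definitions, $n^{-1}\W(\Theta)=-\sum_{x,y}c(x,y)p_xr_y$, where
\[
c(x,y)=n^{-3/2}\,\varphi'\Big(\frac{x+y-1/2}{2n}\Big)\frac1{L'}\,\check\chi\Big(\frac{x-y+1/2}{L'}\Big).
\]
By Poisson summation, $\sum_{x\in\mathbb Z}\check\chi((x-y+\frac12)/L')=L'$ for large $n$. Hence
\[
\sum_xc(x,y)=\frac1{\sqrt n}\Big[\varphi\Big(\frac yn\Big)-\varphi\Big(\frac{y-1}n\Big)\Big]+O(n^{-5/2}L').
\]
The products $p_{y-1}r_y$ are orthogonal, so the error term contributes a function of norm $O(n^{-2}L')=O(\la/\nu)$. Therefore
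\[
\G\sh(\varphi)-n^{-1}\W(\Theta)\equiv\sum_{x,y}c(x,y)(p_x-p_{y-1})r_y=\sum_x\nabla^\star p_x\,\ell_x .
\]
Here $\ell_x$ is a linear combination of the $r_y$. Its coefficients are tail sums of $c(\cdot,y)$, so they are bounded by $Cn^{-3/2}(1+|x-y|/L')^{-2}$. Thus $|\ell|^2\le Cn^{-2}L'\le C\la/\nu$. Since $\ell_x$ does not depend on $p$, we have $\nabla^\star p_x\,\ell_x=Y_x(E_x\ell_x)$. By Lemma \ref{l:H} the sum is negligible.\qed

\end{document}
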